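# Logarithmic couplings on path space: the KMT theorem for martingales and the sharp Wasserstein rate of the Euler scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Komlós–Major–Tusnády (KMT) strong approximation for martingales. In particular, every real martingale with bounded increments and $\langle M\rangle_\infty=\infty$ satisfies $M_n=B(\langle M\rangle_n)+O(\log\langle M\rangle_n)$ for a Brownian motion $B$. The theorem holds in every dimension, and its proof does not use the independent case. It implies the $O(\log n)$ almost sure invariance principle conjectured by Cuny, Dedecker, Korepanov and Merlevède for nonuniformly expanding maps with exponential tails. We also prove, in every dimension, that the path-space Wasserstein distance between a uniformly elliptic diffusion and its $N$-step Euler scheme has exact order $(\log N)/N$, unless the diffusion matrix is constant.

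## 1. Introduction

Alfonsi, Corbetta and Jourdain [1] computed the time derivative of the Wasserstein distance between the marginals of two Markov processes. One motivation was the analysis of approximation schemes in [2, 3], where marginal bounds are a step towards comparing the laws of whole trajectories. We obtain sharp trajectorial bounds for two basic approximations: that of a discrete process by Brownian motion, and that of a diffusion by its Euler scheme.

### 1.1. Approximation by Brownian motion

For a random walk $S$ with standardized steps having an exponential moment, Komlós, Major and Tusnády [19] constructed a Brownian motion $B$ with
$$
\mathbb P\Big(\max_{k\le n}|S_k-B_k|>C\log n+x\Big)\le Ce^{-x/C}\qquad(n\ge2,\ x\ge0).\tag{KMT}
$$
The order $\log n$ is optimal unless the steps are Gaussian [5]. Sakhanenko [22] treated non-identically distributed steps, and Einmahl [14] and Zaitsev [24] treated independent vectors.

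Under dependence, the best results we know are the following.

* For general martingales, Strassen's theorem [23] gives at best $n^{1/4}$ up to logarithms. This is the limit of the Skorokhod embedding [18].
* For functions of i.i.d. sequences, Berkes, Liu and Wu [7] and Karmakar and Wu [17] obtain the rate $n^{1/p}$ under $p$ moments.
* The rate $\log n$ is known in the presence of regeneration, by Merlevède and Rio [21] and Bashtova and Shashkin [6].
* For dynamical systems with a spectral gap, Gouëzel [16] obtains $n^{1/4+\varepsilon}$ for vector observables. For real observables of nonuniformly expanding maps with exponential tails, Cuny, Dedecker, Korepanov and Merlevède [11] obtain $(\log n)^2$. They conjecture $\log n$, which they leave open even for the doubling map.

Our first result is a quantitative form of Lévy's characterization of Brownian motion.

**Theorem 1.** *Let $(M_k,\mathcal F_k)$ be a martingale in $\mathbb R^d$ with $M_0=0$. Let $T_k$ be an adapted real process with $T_0=0$ and $T_{k+1}-T_k\ge1$. Let $R_k$ be adapted symmetric matrices with $|R_k|\le K$. Assume that*
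$$
M_kM_k^\top-T_k\,\mathrm{Id}+R_k\quad\text{is a martingale},
$$
*and that*
$$
\mathbb E\big[e^{(|M_{k+1}-M_k|+T_{k+1}-T_k)/K}\,\big|\,\mathcal F_k\big]\le K\qquad(k\ge0).
$$
*Then, on an extension of the probability space, there is a standard Brownian motion $B$ such that, with $C=C(d,K)$,*
$$
\mathbb P\Big(\max_{k\le n}|M_k-B(T_k)|>C\log n+x\Big)\le Ce^{-x/C}\qquad(n\ge2,\ x\ge0).\tag{1}
$$

No stationarity, mixing or regularity of the conditional laws is assumed.

**Corollary 2.**

*(a) (KMT) holds for every martingale in $\mathbb R^d$, started at $0$, whose increments have conditional covariance $\mathrm{Id}$ and a uniformly bounded conditional exponential moment.*

*(b) Let $M$ be a real martingale with $M_0=0$, $|M_{k+1}-M_k|\le1$ and $\langle M\rangle_\infty=\infty$ a.s. There are a Brownian motion $B$ and an absolute constant $C$ such that, for $n\ge2$ and $x\ge0$,*
$$
\mathbb P\Big(\sup_{k:\,\langle M\rangle_k\le n}|M_k-B(\langle M\rangle_k)|>C\log n+x\Big)\le Ce^{-x/C}.
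$$

In the next statement, Brownian motions have a general, possibly singular, covariance matrix.

**Corollary 3.**

*(a) Let $(y_k)$ be a stationary Markov chain on a bounded complete separable metric space. Assume that its kernel satisfies $\mathcal W_1(\delta_yP^n,\delta_{y'}P^n)\le C\theta^n\operatorname{dist}(y,y')$ for some $\theta<1$. Then (KMT) holds for $S_k=\sum_{j=1}^kf(y_j)$, for every centred Lipschitz $f$ with values in $\mathbb R^d$.*

*(b) Let $F$ be a nonuniformly expanding map in the sense of [11, §2.1], with exponential return-time tails and physical measure $\mu$. Let $\varphi$ be an $\mathbb R^d$-valued Hölder observable with $\int\varphi\,d\mu=0$. Then there is a Brownian motion $B$ with*
$$
\sum_{j<n}\varphi\circ F^j=B_n+O(\log n)\quad\text{a.s.}
$$

Part (a) assumes the Wasserstein contraction property discussed in [1], and needs no irreducibility. Part (b) proves the conjecture of [11] and extends it to vector observables.

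### 1.2. The Euler scheme

Let $b:\mathbb R^d\to\mathbb R^d$ and $\sigma:\mathbb R^d\to\mathbb R^{d\times d}$ be $C^2$ and bounded together with their first two derivatives. Assume that $a=\sigma\sigma^\top$ is uniformly positive definite. Let
$$
dX_t=b(X_t)\,dt+\sigma(X_t)\,dW_t,\qquad X_0=x_0.
$$
With $h=1/N$, the Euler scheme starts at $x_0$ and is given on $[kh,(k+1)h]$ by
$$
\bar X_t=\bar X_{kh}+b(\bar X_{kh})(t-kh)+\sigma(\bar X_{kh})(W_t-W_{kh}).
$$
Write $\mathcal W_p(X,\bar X)$ for the $p$-Wasserstein distance between their laws on $C([0,1],\mathbb R^d)$, with the supremum norm.

In dimension one, Alfonsi, Jourdain and Kohatsu-Higa [2] proved the bound $N^{-2/3+\varepsilon}$. Clément and Gloter [8] obtained $(\log N)/N$ for a one-dimensional *linear* diffusion coefficient. In higher dimension, [3] bounds the distance between time marginals by $\sqrt{\log N}/N$ and leaves the pathwise problem open. Better pathwise rates are known for modified schemes [10, 13]. For the Euler scheme in dimension $d\ge2$, we know of no general improvement on the strong rate $N^{-1/2}$.

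**Theorem 4.** *For every $d\ge1$ and $1\le p<\infty$ there is a constant $C$ such that*
$$
\mathcal W_p(X,\bar X)\le C\,\frac{\log N}{N}\qquad(N\ge2).
$$
*If $a$ is not constant, there is $c>0$ such that $\mathcal W_1(X,\bar X)\ge c\,(\log N)/N$ for all large $N$.*

If $a$ is constant, the classical strong estimate for additive noise gives $O(1/N)$.

### 1.3. Methods

For Theorem 1 we replace the increments by Gaussian ones, last first, as in Lindeberg's method. Zhai [25] used such a replacement for the Wasserstein distance at the terminal time. The new point is to recouple the *entire Brownian future* at each replacement, so that the path moves by only about $1/t$ at distance $t$. The logarithm is then a harmonic sum. The recoupling uses the innovation process of filtering theory, which is related to the stochastic localization used in [15].

For Theorem 4 we differentiate along an interpolation of laws, in the spirit of [1, 3], but on path space. We first use a rotation due to Cruzeiro, Malliavin and Thalmaier [10]. We then shrink the velocity of the interpolation by a dyadic Gaussian integration by parts. Integration by parts was used for weak errors in [9].

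## 2. Replacing one increment

In Sections 2 and 3, constants depend only on $d$ and $K$. An *$(m,\Sigma)$-motion* is a standard Brownian motion started from an independent $N(m,\Sigma)$ vector. For a path $G$, put
$$
G^*(t)=\sup_{s\ge t}|G_s|/s.
$$

**Lemma 5.** *Let $z=(\xi,\Sigma,v)$ be random with law $\nu$, and let $\Sigma^\circ$ be deterministic. Assume that $v\ge1$, that $\mathrm{Id}\le\Sigma,\Sigma^\circ\le(2K+1)\mathrm{Id}$, and that*
$$
\mathbb E e^{(|\xi|+v)/K}\le K,\qquad \mathbb E\xi=0,\qquad \mathbb E[\xi\xi^\top+\Sigma-v\,\mathrm{Id}]=\Sigma^\circ .
$$
*Suppose that, given $z$, the process $(U_{v+t})_{t\ge0}$ is a $(\xi,\Sigma)$-motion. Using an independent auxiliary Brownian motion, one can construct a $(0,\Sigma^\circ)$-motion $G$ such that, for all $t\ge2v$,*
$$
|U_t-G_t|\le L\big(1+|\xi|+v\,G^*(t)\big),\tag{2}
$$
$$
|U_t-G_t|\le L\big(t^{-1}+G^*(t)^2\big)\quad\text{if }\ t^{-1}+G^*(t)\le1/L.\tag{3}
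$$
*Here $L=L(d,K)$. The construction is jointly measurable in all its data, including $\nu$.*

**Proof.** *Step 1: time inversion.* Put
$$
\Theta=\Sigma-v\,\mathrm{Id},\qquad r_z=\frac1{2v},\qquad D_r=\mathrm{Id}+r\Theta.
$$
Then $|\Theta|\le Cv$, and $\frac12\mathrm{Id}\le D_r\le C\,\mathrm{Id}$ for $r\le r_z$. Define $Y_0=0$ and $Y_r=rU_{1/r}$ for $0<r\le r_z$. After $r_z$, continue $Y$ with the increments of the auxiliary Brownian motion. Let $(\mathcal Y_r)$ be the filtration of $Y$.

Fix $z$ and $t\ge2v$. The law of $(U_s)_{s\ge t}$ differs from that of standard Brownian motion only through its marginal at time $t$, which is $N(\xi,t\,\mathrm{Id}+\Theta)$. Time inversion preserves Wiener measure. Hence, given $z$, the law of $Y$ on $[0,r]$ has density
$$
\Lambda_r(z)=\ell_z(r\wedge r_z,Y_{r\wedge r_z})
$$
with respect to Wiener measure. Here $\ell_z(r,\cdot)$ is the ratio of the $N(r\xi,rD_r)$ and $N(0,r\,\mathrm{Id})$ densities:
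$$
\ell_z(r,y)=(\det D_r)^{-1/2}\exp\Big(\xi\cdot D_r^{-1}y+\tfrac12\,y\cdot\Theta D_r^{-1}y-\tfrac r2\,\xi\cdot D_r^{-1}\xi\Big).
$$
By Girsanov's theorem, $Y_r-\int_0^r\mu_q(z)\,dq$ is a Brownian motion in the filtration $\sigma(z)\vee\mathcal Y_r$, where
$$
\mu_r(z)=1_{\{r<r_z\}}D_r^{-1}(\xi+\Theta Y_r).
$$

*Step 2: the filtered drift.* By Bayes' formula,
$$
m_r:=\mathbb E[\mu_r\mid\mathcal Y_r]=\frac{\int\mu_r(z)\Lambda_r(z)\,\nu(dz)}{\int\Lambda_r(z)\,\nu(dz)}.
$$
Let $\bar Y_r=\sup_{q\le r}|Y_q|$, and suppose that $r,\bar Y_r\le\delta\le1$. Write $p(z)$ for a polynomial in $|\xi|+v$, which may change from line to line. The explicit formulas, together with $1_{\{r\ge r_z\}}\le2vr$, give
$$
|\log\Lambda_r-\xi\cdot Y_r|\le(r+\bar Y_r^2)\,p(z),\qquad \log\Lambda_r\le C+C\delta(|\xi|+v),
$$
$$
|\mu_r-\xi-\Theta Y_r|\le r\,p(z).
$$
Since $|e^u-1-u|\le u^2e^{u^+}$, it follows that
$$
|\Lambda_r-1-\xi\cdot Y_r|\le(r+\bar Y_r^2)\,p(z)\,e^{C\delta(|\xi|+v)}.
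$$
For small $\delta$, these bounds can be integrated against $\nu$. By the moment assumptions, the denominator of $m_r$ is $1+O(r+\bar Y_r^2)$ and the numerator is $\Sigma^\circ Y_r+O(r+\bar Y_r^2)$. Fixing $\delta=\delta(d,K)$ small enough, we get
$$
m_r=\Sigma^\circ Y_r+O(r+\bar Y_r^2)\qquad\text{when }r,\bar Y_r\le\delta.\tag{4}
$$

*Step 3: the coupling.* Let $\rho=\delta\wedge\inf\{r:|Y_r|\ge\delta\}$. We reveal $z$ at time $\rho$, by using the filtration
$$
\mathcal H_r=\{A\in\sigma(z)\vee\mathcal Y_r:\ A\cap\{r<\rho\}\in\mathcal Y_r\}.
$$
Then
$$
\hat\mu_r:=\mathbb E[\mu_r\mid\mathcal H_r]=m_r1_{\{r<\rho\}}+\mu_r1_{\{r\ge\rho\}}.
$$
The innovation $\beta_r=Y_r-\int_0^r\hat\mu_q\,dq$ is a continuous $\mathcal H$-martingale with bracket $r\,\mathrm{Id}$. It is therefore a Brownian motion. Solve
$$
dY'_r=(\mathrm{Id}+r\Sigma^\circ)^{-1}\Sigma^\circ Y'_r\,dr+d\beta_r,\qquad Y'_0=0.
$$
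The computation of Step 1, with $\xi=0$, $\Theta=\Sigma^\circ$ and $r_z=\infty$, shows that the time inversion of a $(0,\Sigma^\circ)$-motion solves this linear equation. By uniqueness in law, $G_t=tY'_{1/t}$ is a $(0,\Sigma^\circ)$-motion. All these formulas are jointly measurable in the data.

*Step 4: the bounds.* Fix $t\ge2v$, and put
$$
r=1/t,\qquad \Delta=Y-Y',\qquad g=G^*(t)=\sup_{q\le r}|Y'_q|.
$$
Then $U_t-G_t=\Delta_r/r$, and
$$
\dot\Delta_q=\hat\mu_q-(\mathrm{Id}+q\Sigma^\circ)^{-1}\Sigma^\circ Y'_q.
$$
For $q\le r$, this is bounded by $C(1+|\xi|+vg+v|\Delta_q|)$. Since $vr\le\frac12$, Gronwall's lemma gives (2).

Now suppose $r+g\le1/L$. Before $\rho$ we have $|\hat\mu_q|\le C$. Thus $|\Delta_q|\le Cr$ and $|Y_q|\le g+Cr$ for $q\le r\wedge\rho$. If $L$ is large, this forces $\rho>r$. By (4),
$$
\dot\Delta_q=\Sigma^\circ\Delta_q+O(q+\bar Y_q^2)=O(r+g^2)\qquad(q\le r).
$$
This gives (3). ∎

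## 3. Proof of Theorem 1

We first treat a finite horizon.

**Proposition 6.** *Under the assumptions of Theorem 1, for every $J$ there is a Brownian motion $B$, independent of $\mathcal F_0$, such that (1) holds for $2\le n\le J$. The constant does not depend on $J$.*

**Proof.** *Step 1: hybrid paths.* Put
$$
\xi_k=M_{k+1}-M_k,\qquad v_k=T_{k+1}-T_k,\qquad \Sigma_k=R_k+(K+1)\mathrm{Id}.
$$
The two martingale properties give
$$
\mathbb E[\xi_k\mid\mathcal F_k]=0,\qquad \mathbb E[\xi_k\xi_k^\top+\Sigma_{k+1}-v_k\mathrm{Id}\mid\mathcal F_k]=\Sigma_k.
$$
We construct $G^J,G^{J-1},\dots,G^0$ so that, given $\mathcal F_k$, the process $G^k$ is a $(0,\Sigma_k)$-motion.

Obtain $G^J$ from independent randomness. Having constructed $G^{k+1}$, apply Lemma 5 conditionally on $\mathcal F_k$, with a fresh auxiliary Brownian motion and
$$
z=(\xi_k,\Sigma_{k+1},v_k),\qquad \Sigma^\circ=\Sigma_k,\qquad U_t=\xi_k+G^{k+1}_{t-v_k}.
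$$
The hypothesis on $U$ holds because $\mathcal F_k\vee\sigma(z)\subset\mathcal F_{k+1}$. Call the output $G^k$, and set
$$
H^k(t)=M_k+G^k_{t-T_k}\quad(t\ge T_k),\qquad B=G^0-G^0_0.
$$
Then $B$ is a Brownian motion independent of $\mathcal F_0$, and
$$
M_k-B(T_k)=H^k(T_k)-H^0(T_k)-G^k_0+G^0_0.\tag{5}
$$

*Step 2: a good event.* Fix $n\le J$ and $x\ge1+\log n$. Let $\kappa$ be a large constant, chosen below. Consider the following conditions.

* **(E1)** For $j\le n$ and $1\le s\le\kappa x$, we have $(G^j)^*(s)\le\sqrt{x/s}$ and $\sup_{u\le s}|G^j_u|\le\sqrt{xs}$.
* **(E2)** The sum of $1+|\xi_j|+v_j$ over any set of at most $x$ consecutive indices $j<n$ is at most $C_0x$.
* **(E3)** For all integers $2\le m\le m_*:=\lceil C_0nx\rceil+2$,
$$
\mathcal N_m(B)^2:=\sum_{i=0}^{m-2}\ \sup_{s\in[i,i+1],\ u\ge m}\frac{|B_u-B_s|^2}{(u-s)^2}\le C_1x.
$$

We claim that, for suitable $C_0,C_1$ independent of $\kappa$, all three hold outside an event of probability at most $C_\kappa ne^{-cx}$.

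For (E1), the variables $\sqrt s\,(G^j)^*(s)$ and $s^{-1/2}\sup_{u\le s}|G_u^j|$ have Gaussian tails uniformly in $s\ge1$, by scaling and time inversion. By monotonicity, a union bound over $j$ and dyadic $s$ suffices.

For (E2), iterate the conditional exponential moment bound and apply Markov's inequality.

For (E3), the $i$-th summand has expectation at most $C/(m-i)$. Hence $\mathbb E\mathcal N_m(B)^2\le C\log m\le Cx$. Let $f$ be a path with $f'\in L^2$, and let $\mathcal M$ be the uncentred Hardy–Littlewood maximal operator. The $i$-th summand of $\mathcal N_m(f)^2$ is at most $4\inf_{[i,i+1]}(\mathcal M|f'|)^2$, so
$$
\mathcal N_m(f)\le2\big\|\mathcal M|f'|\big\|_2\le C\|f'\|_2.
$$
Gaussian concentration for the seminorm $\mathcal N_m$ gives $\mathbb P(\mathcal N_m(B)^2>C_1x)\le e^{-x}$ for large $C_1$. A union bound over $m$ proves the claim.

We now work on the good event. By (E2), $v_j\le C_0x$ for $j<n$, and $T_n\le m_*-2$. Choose $\kappa_0\ge\max(3,2C_0)$ with $\kappa_0^{-1}+\kappa_0^{-1/2}\le1/L$, and require $\kappa\ge\kappa_0$. By (E1) and the monotonicity of $(G^j)^*$, estimate (3) applies to the $j$-th replacement at all times $s\ge\kappa_0x$.

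*Step 3: a bootstrap.* For a number $A\ge x$ chosen below, we prove by induction on $k\le n$ that
$$
\sup_{t\ge T_k}|H^k(t)-H^0(t)|\le A.\tag{6}
$$
The case $k=0$ is trivial. Assume (6) for all indices less than $k$, and fix $t\ge T_k$. Put $s_j=t-T_j$. Then $H^k(t)-H^0(t)=\sum_{j<k}d_j$, where
$$
d_j=H^{j+1}(t)-H^j(t)=\xi_j+G^{j+1}_{s_j-v_j}-G^j_{s_j}.
$$
Note that $s_j-s_{j+1}=v_j\ge1$ and $s_j\ge k-j$. We split the sum into three ranges. The constants below do not depend on $\kappa$ or $A$.

*Range $s_j\le\kappa_0x$.* Here
$$
|d_j|\le C\big(1+|\xi_j|+v_j\sqrt{x/s_j}\big).
$$
If $s_j\ge2v_j$, this follows from (2) and (E1). If $s_j<2v_j$, it follows from the bound $|d_j|\le|\xi_j|+2\sqrt{xs_j}$ given by (E1). The range consists of at most $\kappa_0x$ consecutive indices, and
$$
\sum v_js_j^{-1/2}\le\int_0^{\kappa_0x}s^{-1/2}\,ds.
$$
By (E2), the range contributes at most $Cx$.

*Range $\kappa_0x<s_j\le\kappa x$.* By (3) and (E1), $|d_j|\le2Lx/s_j$. The contribution is at most $Cx\log\kappa$.

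*Range $s_j>\kappa x$.* For $u\ge T_j$, we have $G^j_{u-T_j}=H^j(u)-H^j(T_j)+G^j_0$. The induction hypothesis and $|G_0^j|\le\sqrt x\le A$ give
$$
(G^j)^*(s_j)\le b_j+\frac{3A}{s_j},\qquad b_j:=\sup_{u\ge t}\frac{|B_u-B_{T_j}|}{u-T_j}.
$$
Let $m=\min(\lfloor t\rfloor,m_*)$. In this range the integers $\lfloor T_j\rfloor$ are distinct and at most $m-2$. Hence $\sum b_j^2\le C_1x$ by (E3). By (3), the contribution is at most
$$
L\sum\Big(\frac1{s_j}+2b_j^2+\frac{18A^2}{s_j^2}\Big)\le C\Big(x+\frac{A^2}{\kappa x}\Big).
$$

Altogether, for some $C_2\ge1$,
$$
|H^k(t)-H^0(t)|\le C_2\Big(x\log\kappa+\frac{A^2}{\kappa x}\Big).
$$
Choose $\kappa\ge\kappa_0$ with $4C_2^2\log\kappa\le\kappa$, and take $A=2C_2x\log\kappa$. The right side is then at most $A$, which proves (6).

By (5),
$$
\mathbb P\Big(\max_{k\le n}|M_k-B(T_k)|>Cx\Big)\le Cne^{-cx}\qquad(x\ge1+\log n).
$$
After changing constants, this is (1). ∎

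To finish the proof of Theorem 1, let $J\to\infty$. The joint laws of $((M_k,T_k)_{k\ge0},B)$ have fixed marginals, so they are tight. The event in (1) is open for the product and locally uniform topologies. Every weak limit therefore satisfies (1) for all $n$ and $x$. Disintegrating such a limit realizes $B$ on an extension of the original space. ∎

## 4. Proofs of the corollaries

**Corollary 2.** For (a), take $T_k=k$ and $R_k=0$.

For (b), put $\tau_0=0$ and
$$
\tau_{j+1}=\min\{k:\langle M\rangle_k\ge\langle M\rangle_{\tau_j}+1\},\qquad T_j=\langle M\rangle_{\tau_j}.
$$
Then $1\le T_{j+1}-T_j\le2$. Since $e^u\le1+u+u^2$ on $[-1,1]$, the processes $\exp(\pm M-\langle M\rangle)$ are supermartingales. Consequently,
$$
\mathbb P\Big(\max_{\tau_j\le k\le\tau_{j+1}}|M_k-M_{\tau_j}|>y\ \Big|\ \mathcal F_{\tau_j}\Big)\le2e^{2-y}.
$$
By optional stopping, Theorem 1 applies to $(M_{\tau_j},T_j)$ with $R=0$ and an absolute $K$. A union bound controls the oscillations of $M$ within the first $n+1$ blocks, and those of $B$ over subintervals of $[0,2n+2]$ of length at most $2$. ∎

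**Corollary 3(a).** We use Gordin's martingale decomposition and a second Poisson equation, as in [20]. Let $\pi$ be the invariant law. The series $\sum_nP^n\phi$ converges in the bounded Lipschitz norm for every centred Lipschitz $\phi$. Thus the following functions are bounded and Lipschitz:
$$
\chi=\sum_{n\ge1}P^nf,\qquad q=P\big((f+\chi)(f+\chi)^\top\big)-\chi\chi^\top,\qquad R=\sum_{n\ge0}P^n\big(q-\pi(q)\big).\tag{7}
$$
Since $P(f+\chi)=\chi$, the process
$$
M_k=\sum_{j=1}^kf(y_j)+\chi(y_k)-\chi(y_0)\tag{8}
$$
is a martingale. Its next increment has conditional covariance $q(y_k)$. Hence $M_kM_k^\top-k\,\pi(q)+R(y_k)$ is a martingale.

By stationarity, $M$ takes its values in the range of $\pi(q)$. On that subspace, normalize $\pi(q)$ to the identity and apply Theorem 1 with $T_k=k$. If the subspace is $\{0\}$, there is nothing to prove. ∎

**Corollary 3(b).** We use the following representation from [12], recalled in [11, §2.2].

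There are a countable probability space $(\mathcal A,p)$ and a height function $\tau:\mathcal A\to\{1,2,\dots\}$ with an exponential moment. Let $(g_n)$ be the stationary chain that runs through the excursion $(w,0),\dots,(w,\tau(w)-1)$ and then draws a fresh letter $w\sim p$. Then
$$
(\varphi\circ F^n)_{n\ge0}\overset{\rm law}=\big(\psi(g_n,g_{n+1},\dots)\big)_{n\ge0}.
$$
The function $\psi$ is bounded. For some $\theta<1$, its values differ by at most $C\theta^s$ on trajectories that agree through $s$ returns to level $0$. It is the composition of $\varphi$ with a factor map that does not depend on $\varphi$, so vector observables are allowed.

Extend $(g_n)$ to $n\in\mathbb Z$. Put $S_n=\sum_{0\le j<n}\psi(g_j,g_{j+1},\dots)$ and $\mathcal G_n=\sigma(g_j:j\ge n)$.

*Step 1: a coupling run backwards from time $N$.* Let $N'\le N$ be the starting time of the excursion containing $N$. Let $y_0\in\mathcal A^{\mathbb N}$ list the letters from that excursion onwards. The preceding letters $w_1,w_2,\dots$, read backwards, are i.i.d. with law $p$ and independent of $\mathcal G_N$. Put
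$$
y_k=w_ky_{k-1},\qquad T_k=\sum_{j=1}^k\tau(w_j),\qquad \mathcal F_k=\mathcal G_N\vee\sigma(w_1,\dots,w_k).
$$
Give $\mathcal A^{\mathbb N}$ the metric $\theta^{s}$, where $s$ is the length of the common prefix. The kernel $P\phi(y)=\sum_wp(w)\phi(wy)$ of $(y_k)$ contracts Lipschitz constants by $\theta$. Its invariant law is $\pi=p^{\otimes\mathbb N}$.

Let $f(y)$ be the sum of $\psi$ over the first excursion of $y$. Then $\pi(f)=0$ and
$$
\sum_{j=1}^kf(y_j)=\sum_{N'-T_k\le j<N'}\psi(g_j,g_{j+1},\dots).
$$
The function $y\mapsto f(wy)$ has bounded Lipschitz norm at most $C\tau(w)$. So the functions in (7) are again bounded and Lipschitz, and the martingale (8) satisfies $|M_k-M_{k-1}|\le C\tau(w_k)$.

With $A=\pi(q)/\mathbb E\tau$, the process $M_kM_k^\top-T_kA+R(y_k)$ is a martingale. The law of $y_0$ is absolutely continuous with respect to $\pi$, so $M$ takes its values in the range of $A$. Proposition 6 with $J=N$ provides a Brownian motion $B^N$ of covariance $A$, independent of $\mathcal G_N$.

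Outside an event of probability $C/N$, all the excursions involved have length at most $C\log N$. With the same probability bound, $B^N$ oscillates by at most $C'\log N$ over intervals of that length meeting $[0,N]$. Since $T_N\ge N$ and $\psi$ is bounded,
$$
\mathbb P\Big(\max_{n\le N}|S_N-S_{N-n}-B^N_n|>C\log N\Big)\le C/N.\tag{9}
$$

*Step 2: gluing.* Let $N_0=0$ and $N_i=2^{2^i}$ for $i\ge1$. We use (9) with $N=N_i$, only for $n\le N_i-N_{i-1}$. This involves only the joint law of $B^{N_i}$ and $(g_j)_{j\ge N_{i-1}}$. We may therefore realize $B^{N_i}$ as a function of $(g_j)_{j\ge N_{i-1}}$ and a fresh uniform variable $U_i$.

Then $B^{N_i}$ is independent of $\mathcal G_{N_i}\vee\sigma(U_l:l>i)$, while every $B^{N_l}$ with $l>i$ is measurable for that $\sigma$-field. Thus the $B^{N_i}$ are independent.

Reverse the increments of $B^{N_i}$ on $[0,N_i-N_{i-1}]$, and concatenate the pieces into a Brownian motion $B$. By (9) and Borel–Cantelli, almost surely, for $N_{i-1}<n\le N_i$,
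$$
|S_n-B_n|\le O(1)+C\sum_{l=1}^i\log N_l=O(\log n).\qquad∎
$$

## 5. The Euler scheme: upper bound

The notation from here on is independent of Sections 2–4. We may assume that $N$ is large. Put
$$
\xi_k=h^{-1/2}(W_{(k+1)h}-W_{kh}),\qquad \mathcal F_k=\sigma(W_t:t\le kh).
$$
We write $\mathcal O(\varepsilon)$ for a variable whose $L^q$ norm is at most $C_q\varepsilon$ for every $q<\infty$, uniformly in all indices.

If $r_k=\mathcal O(\varepsilon)$ is $\mathcal F_{k+1}$-measurable and $\mathbb E[r_k\mid\mathcal F_k]=\mathcal O(\varepsilon')$, Burkholder's inequality gives
$$
\max_{m\le n}\Big|\sum_{k<m}r_k\Big|=\mathcal O(\sqrt n\,\varepsilon+n\varepsilon').\tag{10}
$$
The same holds for any other filtration.

For a 3-tensor $A$, a vector $z$ and a matrix $H$, write
$$
A[z]_{ij}=\sum_lA_{ijl}z_l,\qquad (A:H)_i=\sum_{j,l}A_{ijl}H_{jl}.
$$
The Hermite tensors are
$$
H_2(z)=zz^\top-\mathrm{Id},\qquad H_3(z)_{ijl}=z_iz_jz_l-\delta_{ij}z_l-\delta_{il}z_j-\delta_{jl}z_i.
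$$
The full contraction of two 3-tensors is denoted by a dot.

### 5.1. Reduction to two chains

Define a tensor field $T$ by $T(x)[z]=\sigma(x)^{-1}D\sigma(x)(\sigma(x)z)$, where $D\sigma(x)(v)$ is the derivative in direction $v$. Put
$$
s_{ijl}=\tfrac12(T_{ijl}+T_{jil}),\qquad \Gamma_{ijl}=s_{ijl}+s_{ilj}-s_{jli}.
$$
Then $\Gamma$ is $C^1_b$ and symmetric in $(j,l)$, and $\Omega=\Gamma-T$ is antisymmetric in $(i,j)$.

Let $Q(x,z)=\frac12\Gamma(x):H_2(z)$. For $\theta\in[0,1]$, define $Z^\theta_0=x_0$ and
$$
Z^\theta_{k+1}=Z^\theta_k+hb(Z^\theta_k)+\sigma(Z^\theta_k)\big(\sqrt h\,\xi_k+\theta hQ(Z^\theta_k,\xi_k)\big).\tag{11}
$$
Thus $Z^0$ is the Euler scheme on the grid.

As a function of the state, the increment in (11) has Lipschitz constant $\mathcal O(\sqrt h)$, and its mean has Lipschitz constant $O(h)$. Burkholder's and Gronwall's inequalities therefore give the usual stability estimate. If an adapted sequence starts at $x_0$ and satisfies (11) up to errors $r_k$ as in (10), its maximal distance to $Z^\theta$ over $N$ steps is $\mathcal O(\sqrt N\varepsilon+N\varepsilon')$.

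Following [10], solve successively on each interval $[kh,(k+1)h]$
$$
d\hat X_t=b(\hat X_t)\,dt+\sigma(\hat X_t)\exp\big(\Omega(\hat X_{kh})[W_t-W_{kh}]\big)\,dW_t,\qquad \hat X_0=x_0.
$$
The exponential is an orthogonal matrix, so $\hat X$ has the law of $X$. By Taylor's formula, the stochastic integrand equals
$$
\sigma(\hat X_{kh})\big(\mathrm{Id}+\Gamma(\hat X_{kh})[W_t-W_{kh}]\big)+\mathcal O(h).\tag{12}
$$
By the symmetry of $\Gamma$, the Itô integral of $\Gamma[W_t-W_{kh}]$ over the step is $hQ$. Thus $(\hat X_{kh})$ satisfies (11) with $\theta=1$ up to errors $\mathcal O(h^{3/2})$. By Itô's formula for $b$, their conditional means are $\mathcal O(h^2)$. Hence
$$
\max_{k\le N}|\hat X_{kh}-Z^1_k|=\mathcal O(h).\tag{13}
$$

Let $\beta_k$ be $W$ minus its linear interpolation on the $k$-th step. These bridges are independent of $(\xi_k)$. For a grid path $z$, let $\mathcal I(z)$ be its linear interpolation plus $\sigma(z_k)\beta_k$ on the $k$-th step. Then $\bar X=\mathcal I(Z^0)$, and $\mathcal I$ has Lipschitz constant $\mathcal O(1)$.

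We have $\max_k\sup_{t\in[kh,(k+1)h]}|W_t-W_{kh}|^2=\mathcal O(h\log N)$. The integral of the remainder in (12) has supremum $\mathcal O(h^{3/2})$ on each step, and hence $\mathcal O(h)$ over all steps. Together with (13), this gives $\|\hat X-\mathcal I(Z^1)\|_\infty=\mathcal O(h\log N)$. Therefore
$$
\mathcal W_p(X,\bar X)\le Ch\log N+C\,\mathcal W_p(Z^0,Z^1),\tag{14}
$$
where grid paths carry the maximum norm.

### 5.2. A divergence identity

Extend the chains to $2^L$ steps, where $N\le2^L<2N$. Fix $\theta$ and write $Z=Z^\theta$. For a vector field $u=(u_k)_{k<2^L}$ depending on $(\xi_k)$, its Gaussian divergence is
$$
\delta(u)=\sum_k\big(\xi_k\cdot u_k-\operatorname{div}_{\xi_k}u_k\big).
$$
Integration by parts gives $\mathbb E\sum_k\partial_{\xi_k}\Phi\cdot u_k=\mathbb E[\Phi\,\delta(u)]$. We apply this only to $C^1$ functions that, with their derivatives, grow polynomially.

Let $A(x)$ be the full symmetrization of $\frac12\Gamma(x)$. For a dyadic block $I\subset\{0,\dots,2^L-1\}$, define
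$$
A_I=A(Z_{\min I}),\qquad B_I=A_I-A_{\mathrm{parent}(I)},\qquad \zeta_I=|I|^{-1/2}\sum_{k\in I}\xi_k.
$$
For the root block, set $B_I=A_I$. If $|I|>1$, let $\varepsilon_I$ equal $+1$ on the left half of $I$ and $-1$ on the right half. For singletons, set $\varepsilon_I=0$. Put $\eta_I=|I|^{-1/2}\sum_{k\in I}\varepsilon_I(k)\xi_k$, and
$$
w^I_k=\frac1{|I|}\Big(3\varepsilon_I(k)\,A_I[\eta_I]\zeta_I+B_I:H_2(\zeta_I)\Big)\quad(k\in I),\qquad w_k=\sum_{I\ni k}w^I_k.\tag{15}
$$

**Lemma 7.** *With $Q_k=Q(Z_k,\xi_k)$, we have $\delta\big((Q_k)\big)=\delta\big((w_k)\big)$.*

**Proof.** Put $c_I=|I|^{-1/2}A_I\cdot H_3(\zeta_I)$. Since $Z_k$ does not depend on $\xi_k$ and $H_3$ is symmetric,
$$
\delta\big((Q_k)\big)=\sum_{|I|=1}c_I.
$$
The tensors $A_I$ and $B_I$ do not depend on $(\xi_k)_{k\in I}$. The two terms of $w^I$ therefore have divergences
$$
c'_I=3|I|^{-1/2}\,\zeta_I\cdot\big(A_I:H_2(\eta_I)\big)\,1_{\{|I|>1\}},\qquad c''_I=|I|^{-1/2}B_I\cdot H_3(\zeta_I).
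$$
For a symmetric tensor $A$, expansion gives
$$
\sqrt2\sum_\pm A\cdot H_3\Big(\frac{\zeta\pm\eta}{\sqrt2}\Big)=A\cdot H_3(\zeta)+3\,\zeta\cdot\big(A:H_2(\eta)\big).
$$
The two children $I'$ of $I$ have $\zeta_{I'}=(\zeta_I\pm\eta_I)/\sqrt2$. Hence $\sum_{I'}(c_{I'}-c''_{I'})=c_I+c'_I$. Sum this over all $I$ with $|I|>1$, and use $c_{\rm root}=c''_{\rm root}$. The result is $\sum_{|I|=1}c_I=\sum_I(c'_I+c''_I)$. ∎

By Lemma 7, the field $u_k=\sqrt h\,(Q_k-w_k)$ has divergence zero. Define
$$
V^\theta=\partial_\theta Z^\theta-\sum_k(\partial_{\xi_k}Z^\theta)\,u_k.
$$
For every smooth compactly supported function $F$ of the grid path,
$$
\frac{d}{d\theta}\mathbb EF(Z^\theta)=\mathbb E\big[DF(Z^\theta)V^\theta\big].
$$
So the laws of $Z^\theta$ solve the continuity equation with velocity $\mathbb E[V^\theta\mid Z^\theta]$.

The superposition principle [4, Theorem 8.2.1] states that a narrowly continuous solution in Euclidean space, with velocity in $L^p$ for some $p>1$, is the family of marginals of a random integral curve of that velocity. Minkowski's and Jensen's inequalities then give
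$$
\mathcal W_p(Z^0,Z^1)\le\int_0^1\Big\|\max_m|V^\theta_m|\Big\|_{L^p}\,d\theta.\tag{16}
$$

### 5.3. The size of the velocity

In view of (14) and (16), it remains to prove $\max_m|V_m|=\mathcal O(h\log N)$.

Let $P_k$ be the Jacobian of (11) in the state, and put $G_k=\sigma(Z_k)\big(\mathrm{Id}+\theta\sqrt h\,\Gamma(Z_k)[\xi_k]\big)$. Differentiating (11) gives $V_0=0$ and
$$
V_{k+1}=P_kV_k+hG_kw_k-\theta h^{3/2}\gamma_k,\qquad \gamma_k=\sigma(Z_k)\,\Gamma(Z_k)[\xi_k]\,Q_k.
$$

In this recursion, replace $P_k$ by $\mathrm{Id}$ whenever $|\xi_k|>h^{-1/4}$. This changes $V$ only on an event whose probability is smaller than every power of $h$. Products of consecutive $P_k$ are $\mathcal O(1)$ in both versions, so both versions of $\max|V_m|$ are $\mathcal O(h^{-C})$. The change is therefore negligible.

Now $P_k$ is invertible. For a bounded Lipschitz tensor field $\Lambda$,
$$
P_k^{\pm1}=\mathrm{Id}\pm\sqrt h\,\Lambda(Z_k)[\xi_k]+O\big(h(1+|\xi_k|^4)\big).
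$$
Put $J_m=P_{m-1}\cdots P_0$ and $E_k=J_{k+1}^{-1}G_k$. By Burkholder's and Gronwall's inequalities, the maxima of $|J_m|$, $|J_m^{-1}|$ and $|E_k|$ are $\mathcal O(1)$. Moreover,
$$
J_m^{-1}V_m=h\sum_{k<m}E_kw_k-\theta h^{3/2}\sum_{k<m}J_{k+1}^{-1}\gamma_k.\tag{17}
$$
The variable $\gamma_k$ is odd in $\xi_k$, so $\mathbb E[J_{k+1}^{-1}\gamma_k\mid\mathcal F_k]=\mathcal O(\sqrt h)$. By (10), the last term of (17) has maximum $\mathcal O(h)$.

We split $\sum_{k<m}E_kw_k$ according to whether a block $I$ is contained in $[0,m)$ or is cut by $m$.

*Complete blocks.* Let $i=\min I$ and $\tau=h|I|$. Freezing coefficients at time $i$ and applying (10) gives, for $i\le k\le i+|I|$,
$$
Z_k=Z_i+\sqrt h\,\sigma(Z_i)\sum_{i\le l<k}\xi_l+\mathcal O(\tau),
$$
$$
J_k^{-1}=J_i^{-1}-\sqrt h\,J_i^{-1}\sum_{i\le l<k}\Lambda(Z_i)[\xi_l]+\mathcal O(\tau).
$$
Consequently, for $k\in I$,
$$
E_k=J_i^{-1}\sigma(Z_i)+E_k^{\rm lin}+\mathcal O(\tau).
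$$
Here $E^{\rm lin}_k=\mathcal O(\sqrt\tau)$ is linear in $(\xi_l)_{l\in I}$, with $\mathcal F_i$-measurable coefficients.

Consider $r_I=\sum_{k\in I}E_kw^I_k$. The first term of (15) sums to zero over $k\in I$, and it is even in $(\xi_l)_{l\in I}$. So the constant part of $E_k$ contributes nothing, and the linear part contributes a term of conditional mean zero. The second term of (15) has conditional mean zero. It is $\mathcal O(\sqrt\tau/|I|)$, because $A$ is bounded and Lipschitz and hence $B_I=\mathcal O(\sqrt\tau)$. Therefore
$$
r_I=\mathcal O(\sqrt\tau),\qquad \mathbb E[r_I\mid\mathcal F_i]=\mathcal O(\tau).
$$
There are at most $2/\tau$ blocks of this length. By (10), their partial sums have maximum $\mathcal O(1)$. Summing over the $L+1$ lengths gives $\mathcal O(\log N)$.

*Cut blocks.* All these blocks contain $m-1$. Their total contribution is at most
$$
C\max_k|E_k|\sum_{I\ni m-1}\big(1+|\zeta_I|^2+|\eta_I|^2\big).
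$$
Along this branch of the dyadic tree, the recursion $\zeta_{I'}=(\zeta_I\pm\eta_I)/\sqrt2$ gives
$$
\sum|\zeta_I|^2\le C\Big(|\zeta_{\rm root}|^2+\sum|\eta_I|^2\Big).
$$
The bracket is chi-square with $d(L+1)$ degrees of freedom. By a union bound, its maximum over the $2^L$ branches is $\mathcal O(L)$.

Thus (17) gives $\max_m|V_m|=\mathcal O(h\log N)$. This proves the upper bound in Theorem 4. ∎

## 6. The Euler scheme: lower bound

Assume that $a$ is not constant.

*Step 1: a direction of nonzero skewness.* For a unit vector $e$, put $\alpha_e(x)=\frac12\,e\cdot\Gamma(x)[e]e$. With $g=a^{-1}$ and $v=\sigma(x)e$, the antisymmetry of $\Omega$ gives
$$
\alpha_e(x)=\tfrac12\,e\cdot\sigma(x)^{-1}D\sigma(x)(v)\,e=-\tfrac14\,v\cdot Dg(x)(v)\,v.
$$
Suppose this vanishes for all $x$ and $e$. Then $v\cdot g(x+tv)v$ is constant in $t$ for all $x$ and $v$. Hence
$$
(y-x)\cdot g(x)(y-x)=(y-x)\cdot g(y)(y-x)\qquad\text{for all }x,y.
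$$
Take $y=Rv$, divide by $R^2$, and let $R\to\infty$. Since $g$ is bounded, $v\cdot g(x)v=\lim_Rv\cdot g(Rv)v$, which does not depend on $x$. Then $a$ is constant, a contradiction.

Changing the sign of $e$ if necessary, we may therefore fix $e$ so that $\alpha=\alpha_e$ is positive somewhere. By ellipticity and the support theorem, $X$ visits $\{\alpha>0\}$ before time $1$ with positive probability. So for $\chi=\alpha^++\epsilon$, with $\epsilon>0$ small enough,
$$
c_*:=\mathbb E\,\frac{\int_0^1(\chi\alpha)(X_t)\,dt}{1+\int_0^1\chi(X_t)\,dt}>0.
$$

*Step 2: a test function.* Let $\lambda=(\frac12\log N)^{1/2}$, and let $\Pi$ be the projection onto the unit ball. For a grid path $z$, define
$$
n_k(z)=h^{-1/2}\sigma(z_k)^{-1}\,\Pi\big(z_{k+1}-z_k-hb(z_k)\big),
$$
$$
S(z)=h\sum_{k<N}\chi(z_k)\exp\big(\lambda\, e\cdot n_k(z)-\lambda^2/2\big),\qquad F(z)=\frac{\sqrt h}{\lambda}\log\big(1+S(z)\big).
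$$
The logarithm of each summand is $C\lambda/\sqrt h$-Lipschitz for the maximum norm. Hence $F$ is $C$-Lipschitz, uniformly in $N$. By (13),
$$
\mathbb EF(Z^1)-\mathbb EF(Z^0)\le C\,\mathcal W_1(X,\bar X)+Ch.\tag{18}
$$

*Step 3: evaluation.* The stability estimate of §5.1 gives $\max_k|Z^\theta_k-X_{kh}|=\mathcal O(\sqrt h)$ for $\theta=0,1$.

Let $\mathcal E=\{\max_{k<N}|\xi_k|\le\log N\}$. Its complement has probability smaller than every power of $h$, so it contributes $o(h)$ to the left side of (18). On $\mathcal E$, for large $N$,
$$
n_k(Z^0)=\xi_k,\qquad n_k(Z^1)=\xi_k+\sqrt h\,Q(Z^1_k,\xi_k).
$$
Put $\omega_k=\exp(\lambda\, e\cdot\xi_k-\lambda^2/2)$. Expanding the exponential gives, on $\mathcal E$,
$$
S(Z^1)-S(Z^0)=\lambda h^{3/2}\sum_k\omega_k\chi(Z^1_k)\,e\cdot Q(Z^1_k,\xi_k)+O\big(h\log^5N+|Z^1-Z^0|_\infty\big)\,h\sum_k\omega_k.
$$
By a Gaussian shift,
$$
\mathbb E\omega_k=1,\qquad \mathbb E[\omega_k\,e\cdot Q(x,\xi_k)]=\lambda^2\alpha(x).
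$$
Both variables have second moment at most $C\sqrt N\log^2N$. By orthogonality of martingale differences, replacing them by their conditional means in an average $h\sum_k$ costs $o(1)$ in $L^2$. It follows that
$$
\frac{S(Z^1)-S(Z^0)}{\lambda^3\sqrt h}\,1_{\mathcal E}\longrightarrow\int_0^1(\chi\alpha)(X_t)\,dt\quad\text{in }L^1.
$$
In the same way, $S(Z^0)$ and $S(Z^1)$ converge in probability to $\int_0^1\chi(X_t)\,dt$. The derivative of $s\mapsto\log(1+s)$ is bounded by $1$ on $[0,\infty)$, so the mean value theorem gives
$$
\frac{\mathbb EF(Z^1)-\mathbb EF(Z^0)}{h\lambda^2}\longrightarrow c_*>0.
$$
With (18), this yields $\mathcal W_1(X,\bar X)\ge c\,h\log N$ for large $N$. Theorem 4 is proved. ∎
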